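# Global dynamics of the mean-field Kuramoto model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the kinetic Kuramoto equation with non-identical frequencies and large, merely integrable initial data. For every even unimodal frequency density we prove that Kuramoto's coupling $K_c$ is the exact global threshold for decay. We prove that every solution converges to the incoherent or to the partially locked state, and generically to the latter, in three cases: just above $K_c$ for smooth unimodal densities with a strict peak; at every $K>K_c$ for the Gaussian, on an open set containing all reflection-symmetric data; and at every $K>K_c$ for scale mixtures of Cauchy laws. For densities of arbitrary shape with regular tails, we prove generic synchronization above a coupling that does not depend on the initial datum.

## 1. Introduction

The mean-field Kuramoto equation is
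$$\partial_tf+\partial_\theta\big[(\omega+K\operatorname{Im}(re^{-i\theta}))f\big]=0,\qquad r(t)=\int e^{i\theta}f(t,d\theta,d\omega).$$
It is well posed for probability measures on $\mathbb T\times\mathbb R$ [L], and it conserves the frequency marginal $g(\omega)\,d\omega$.

Let $X$ be the complete metric space of probability densities with marginal $g$, with the $L^1$ distance. The equation is solved by characteristics in both time directions, so its time-$t$ maps are homeomorphisms of $X$. For even $g$, the set
$$X_{\rm sym}=\{f\in X: f(-\theta,-\omega)=f(\theta,\omega)\}$$
is closed and invariant.

The *incoherent state* is $g/2\pi$. In the *locked state* $f_{Q,\Omega,\varphi}$, oscillators with $|\omega-\Omega|\le Q$ sit at $\varphi+\arcsin((\omega-\Omega)/Q)$. The others have phase density proportional to $|\omega-\Omega-Q\sin(\theta-\varphi)|^{-1}$.

A solution *decays* if it converges weakly to $g/2\pi$. It *synchronizes to $(Q,\Omega)$* if its distance to $\{f_{Q,\Omega,\varphi}:\varphi\in\mathbb T\}$ tends to zero in a metric for weak convergence.

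Call $g$ *unimodal* if it is bounded, even and nonincreasing on $[0,\infty)$, with $g(0)=g(0+)$. For such $g$ put
$$\Phi(Q)=\int_{-\pi/2}^{\pi/2}\cos^2\theta\;g(Q\sin\theta)\,d\theta,\qquad K_c=\frac1{\Phi(0)}=\frac2{\pi g(0)}.$$
The function $\Phi$ is nonincreasing, and strictly decreasing where $\Phi<\Phi(0)$. For $K>K_c$, the self-consistency equation $K\Phi(Q)=1$ therefore has a unique root $Q_*>0$. Kuramoto [K] predicted that $r\to0$ for $K<K_c$, and that $|r|\to Q_*/K$ for $K>K_c$. Strogatz [S] singled out global stability and convergence as open problems.

### Previous results

* Benedetto, Caglioti and Montemagno [BCM] proved global convergence for identical oscillators. For non-identical ones they identified the limit *assuming* that $r(t)$ converges, and showed that the entropy grows at rate $K|r|^2$.
* The local theory is well developed for smooth data. It covers stability of incoherence and the bifurcation [SM, C, FGG, D], and stability of partially locked states [MS, DFG]. See the survey [DF].
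* Dietert [D] proved global decay for data of finite energy when $K<2/\|\hat g\|_{L^1(0,\infty)}$. This bound equals $K_c$ when $\hat g\ge0$, as for the Gaussian. Otherwise it is smaller, and for the uniform law it is zero.
* For rational $g$ and analytic data, Ott and Antonsen [OA] reduced the asymptotics to an ODE, which they solved for the Cauchy law.
* For $g$ supported in $[-M,M]$ and $C^1$ data, Morales and Poyato [MP], following [CCHKK, HKMP], proved exponential synchronization when $K\ge CM/|r(0)|^3$. This threshold depends on the datum. For $N$ oscillators, the datum-independent threshold of Ha and Ryoo [HR] grows linearly in $N$.

To my knowledge, no large-data convergence theorem was known in the regime of partial locking, apart from the finite-dimensional reductions.

### New results

**Theorem A (the global threshold).** *Let $g$ be unimodal.*

1. *For every initial probability measure with marginal $g$ and every $T>0$, the number $Q_T=K\big(\frac1T\int_0^T|r|^2\big)^{1/2}$ satisfies*
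$$Q_T^2\Big(\frac1K-\Phi(Q_T)\Big)\le\frac{\log4}{T}.\tag{1}$$
*In particular $\int_0^\infty|r|^2\le\frac{\log 4}{K(1-K/K_c)}$ if $K<K_c$, and $\limsup Q_T\le Q_*$ if $K>K_c$.*
2. *If $K<K_c$, every solution starting in $X$ decays. The same holds at $K=K_c$ if $g(\omega)<g(0)$ for $\omega\neq0$.*
3. *If $K>K_c$, the data whose solutions decay form a meagre subset of $X$.*

Say that *Kuramoto's scenario holds on $U\subset X$* if every solution starting in $U$ either decays or synchronizes to $(Q_*,0)$, and the second alternative holds on a relatively open dense subset of $U$.

**Theorem B (global convergence).** *Kuramoto's scenario holds in each of the following cases.*

1. *On $X$, for $K_c<K<K_c+\varepsilon(g)$, if $g\in W^{4,1}$ is unimodal, has a finite first moment, and satisfies $g(\omega)<g(0)$ for $\omega\ne0$.*
2. *On $X_{\rm sym}$, and on an open neighbourhood of $X_{\rm sym}$ in $X$, for every $K>K_c$, if $g$ is a centred Gaussian.*
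3. *On $X$, for every $K>K_c$, if $g(\omega)=\int_0^\infty\frac{y}{\pi(\omega^2+y^2)}\,\Pi(dy)$ for a probability measure $\Pi$ with $\int y^{-1}d\Pi<\infty$.*

Case 2 includes all data $g(\omega)\rho(\theta)$ with $\rho$ even, and all $L^1$-small perturbations of incoherence, symmetric or not. Case 3 includes the symmetric stable laws of index at most one.

**Theorem C (strong coupling, uniformly in the datum).** *Let $g$ be any probability density with a finite first moment. Assume that outside some compact set $g$ is $C^4$ and $\omega^jg^{(j)}$ is integrable for $1\le j\le4$. There are $K_0$ and $C$, depending only on $g$, with the following property.*

*For each $K\ge K_0$ there is a pair $(Q,\Omega)$ such that every solution starting in $X$ either synchronizes to $(Q,\Omega)$ or satisfies $\limsup|r|\le C/K$. The first alternative holds on an open dense subset of $X$.*

This covers every compactly supported density and every finite mixture of Gaussians. No symmetry or unimodality is needed.

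**What is not proved.** Convergence at intermediate $K$ remains open for general unimodal $g$, and for the Gaussian outside the open set in B(2). No convergence rates are claimed, and convergence is modulo rotations.

**Sources of the method.** The Riccati equation and its continuation to complex frequencies come from [OA]; see also [MMS]. We regard its bounded solution as the Weyl function of a Dirac operator with potential $Kr(t)$. Theorem A combines the entropy identity of [BCM] with a weighted nonlinear Plancherel identity, in the spirit of [De, KS]. Theorem B uses the multiplier $\dot r$, as in Popov's stability criterion. For the Gaussian, the sign of the resulting dissipation comes from a Feynman–Kac formula.

## 2. Reduction to an equation for the order parameter

Write $q=Kr$, $\sigma=-i\omega$, $y=\operatorname{Im}\omega=\operatorname{Re}\sigma$ and $\hat g(t)=\int e^{i\omega t}g\,d\omega$. Along characteristics, $z=e^{i\theta}$ solves
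$$\dot z=-\sigma z+\tfrac12(q-\bar qz^2).\tag{2}$$

Consider (2) for any measurable $q$ with $|q|\le K$, and for $y\ge0$. The function $h=1-|z|^2$ satisfies
$$\dot h=2y|z|^2-\operatorname{Re}(\bar qz)\,h.\tag{3}$$
So the closed unit disc is forward invariant, and there $\dot h\ge2y-(2y+K)h$.

Put $p=\sigma+\bar qz$. By (3), $\operatorname{Re}p\ge y-\dot h/h$. The difference of two solutions has logarithmic derivative $-(p_1+p_2)/2$. Hence, for $y>0$, solutions in the disc converge to each other exponentially, uniformly in $q$.

There is therefore a unique solution $z_q(t,\omega)$ that lies in the disc for all $t\in\mathbb R$. It satisfies
$$1-|z_q|^2\ge\frac{2y}{2y+K},\qquad \Big|e^{-\int_s^tp}\Big|\le\Big(1+\frac Ky\Big)e^{-y(t-s)}.\tag{4}$$
It is analytic in $\omega\in\mathbb C_+$ and depends continuously on $q|_{(-\infty,t]}$ in $L^1_{\rm loc}$. Its boundary values solve (2) for almost every real $\omega$.

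For constant $q$ it equals
$$\mathfrak z(q)=\frac q{\sigma+\kappa},\qquad\kappa=\sqrt{\sigma^2+|q|^2}=\sigma+\bar q\,\mathfrak z(q),\qquad\operatorname{Re}\kappa\ge y.$$
For $Q>0$, the value $\mathfrak z(Q)$ is $e^{i\theta}$ at $\omega=Q\sin\theta$, $|\theta|\le\pi/2$, and is purely imaginary for real $|\omega|>Q$. Its powers are the conditional Fourier coefficients of $f_{Q,0,0}$. For even $g$ we have $\int\mathfrak z(q)g=q\,\Phi(|q|)$.

Since Poisson kernels span a dense subspace of $L^1(\mathbb R)$, we have:

**(F)** *If uniformly bounded analytic functions on $\mathbb C_+$ converge pointwise, then their boundary values converge weak-$*$ in $L^\infty(\mathbb R)$.*

Put $Z_q(t)=\int z_q(t,\omega)g(\omega)\,d\omega$. An **orbit** is a function $q$ on $\mathbb R$ with $|q|\le K$ and $q=KZ_q$. Orbits, and the functions $Kr$, have the common modulus of continuity $u\mapsto K\int\min(2,(|\omega|+K)u)\,g$. The set of orbits is compact for locally uniform convergence, and is invariant under translations and rotations.

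**Lemma 1.** *Let $f_0^n\to f_0$ in $X$ and $t_n\to\infty$. Along a subsequence, $q^n(t_n+\cdot)$ converges locally uniformly to an orbit $q$, called a limit orbit. For $k\ge0$ and $\psi\in L^\infty$,*
$$\int e^{ik\theta}\psi(\omega)f^n(t_n+t)\longrightarrow\int z_q(t,\omega)^k\psi g\,d\omega.$$

*Proof.* Extract a locally uniform limit $q$. Let $\zeta_n(\theta,\omega)$ be the value at time $t_n+t$ of the solution of (2) with field $q^n$ and initial value $e^{i\theta}$. The left side equals $\iint\zeta_n^k\psi f_0+o(1)$.

By exponential contraction, $\zeta_n(\theta,\omega)\to z_q(t,\omega)$ for $\omega\in\mathbb C_+$. Apply (F) for almost every $\theta$, and then dominated convergence in $\theta$. The case $k=1$, $\psi=1$ shows that $q$ is an orbit. ∎

Given $(Q,\Omega)$, define
$$d_q(t)=\min_\varphi\max_{t-1\le s\le t}|q(s)-Qe^{i(\Omega s+\varphi)}|.$$
By Lemma 1, a solution decays if and only if $r\to0$, and it synchronizes if $d_q(t)\to0$. We shall use the following stability property.

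**(S)** *There is $\delta>0$ such that every orbit with $d_q\le\delta$ on $(-\infty,0]$ has $d_q(0)=0$.*

By translation and continuity, such an orbit then has $d_q\equiv0$ on $\mathbb R$.

**Lemma 2.** *Assume (S). If the limit orbit in Lemma 1 has $d_q(t)\to0$ as $t\to+\infty$, then so does $q^n$ for all large $n$ in the subsequence. Moreover, $\mathcal B=\{f_0\in X:d_q(t)\to0\}$ is open.*

*Proof.* Choose $T$ with $d_q\le\delta/2$ on $[T,\infty)$. Suppose that for infinitely many $n$ there is a first time $s_n>t_n+T$ with $d_{q^n}(s_n)=\delta$. Then $s_n-t_n\to\infty$, and a limit orbit along $s_n$ contradicts (S).

So for large $n$ we have $d_{q^n}\le\delta$ eventually. By (S), all limit orbits of this solution have $d\equiv0$, which gives $d_{q^n}(t)\to0$.

If $f_0^n\to f_0\in\mathcal B$, choose $t_n\to\infty$ so slowly that $\sup_{[0,2t_n]}|r^n-r|\to0$. The resulting limit orbits have $d\equiv0$, and the first part applies. ∎

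**Lemma 3.** *Let $g$ be unimodal and $K>K_c$. For some $\delta>0$, all the closed sets $F_T=\{f_0:|r|\le\delta\text{ on }[T,\infty)\}$ are nowhere dense, both in $X$ and in $X_{\rm sym}$.*

This proves Theorem A(3).

*Proof.* Let $\chi$ be the Laplace transform of $\hat g/2$. On $(0,\infty)$ it is real, with limits $1/K_c$ at $0$ and $0$ at $\infty$. So $K\chi(\lambda)=1$ for some $\lambda>0$. Choose $\mu\in(0,\lambda)$ such that $|1-K\chi|$ is bounded below on the line $\operatorname{Re}=\mu$. Put $\|u\|=\|e^{-\mu t}u\|_{L^2(0,\infty)}$.

Suppose $f_0$ is interior to $F_T$. Set
$$r_k(s,u)=\int e^{ik\theta+i\omega u}f(s),\qquad \eta(u)=\sup_{s\ge T',\;k=1,2}|r_k(s,u)|.$$
By Lemma 1, (4) and (F), the limit of $\eta(u)$ as $T'\to\infty$ is $o(1)$ as $\delta\to0$. This holds for each $u$, uniformly in $f_0$. We may thus fix $T'\ge T$ so that $e^{-\mu u}\eta$ is $o(1)$ in $L^1\cap L^2$. Take $T'$ as the new time origin.

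Let $\tilde f(0)=(1-\epsilon)f(0)+\epsilon g(1+\cos\theta)/2\pi$. This perturbation preserves symmetry. Since the flow maps are homeomorphisms, $|\tilde r|\le\delta$ on $[0,\infty)$ for small $\epsilon>0$.

Duhamel's formula for (2) shows that $v=\tilde r-r$ solves $v-\frac K2\hat g*v=\frac\epsilon2\hat g+G$, where
$$G(t)=-\epsilon r_1(0,t)-\frac K2\int_0^t\Big[\bar v(s)\,r_2(s,t-s)+\overline{\tilde r(s)}\,(\tilde r_2-r_2)(s,t-s)\Big]ds.$$
Comparing characteristics gives
$$|\tilde r_2-r_2|(s,u)\le2\epsilon+2K\int_0^se^{K\delta(s-s')}|v(s')|\,ds'.$$
By Young's inequality, $\|G\|\le o(1)(\epsilon+\|v\|)$. By Plancherel's theorem, $\|v\|\le C(\epsilon+\|G\|)$. Hence $\|G\|=o(1)\epsilon$.

Taking the Laplace transform at $\lambda$ now gives $0=\epsilon/K+o(1)\epsilon$. This is impossible for small $\delta$. ∎

Lemmas 1–3 and Baire's theorem give the following criterion, in which $(Q,\Omega)=(Q_*,0)$.

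**Corollary 4.** *Let $g$ be unimodal, let $K>K_c$, and assume (S). If every nonzero orbit has $d_q(t)\to0$ as $t\to+\infty$, then Kuramoto's scenario holds on $X$. If this is true of every nonzero real orbit, then the scenario holds on $X_{\rm sym}$.*

## 3. Proof of Theorem A

Fix an interval $[s,t]$ of length $T$ and a continuous field $q$ with $Q^2:=\frac1T\int_s^t|q|^2>0$. Let $z^\zeta$ solve (2) with $z^\zeta(s)=\zeta$. Put
$$w(\omega)=\int_s^t\bar q\,z^0,\qquad L=\operatorname{Re}w.$$
The function $w$ is bounded and analytic on $\mathbb C_+$. By (3), $L=-\log(1-|z^0(t)|^2)\ge0$ on $\mathbb R$.

Equation (2) is linearized by $z=B/A$, where $\dot A=\bar qB/2$ and $\dot B=i\omega B+qA/2$. Therefore
$$\exp\Big(\tfrac12\int_s^t\bar q\,z^\zeta\Big)=A(\omega)\,(1+\beta(\omega)\zeta).\tag{5}$$
Here $A=e^{w/2}$ extends to an entire function with $|A|\le Ce^{T|\operatorname{Im}\omega|}$. The left side of (5) never vanishes for $|\zeta|\le1$, so $|\beta|<1$ on $\overline{\mathbb C_+}$.

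**Lemma 5.** *We have $\int L\,d\omega=\frac\pi2TQ^2$. For unimodal $g$ we have $\int Lg\,d\omega\le TQ^2\Phi(Q)$.*

*Proof.* Let $F$ be bounded and analytic on $\mathbb C_+$, with $\operatorname{Re}F$ nonnegative or integrable on $\mathbb R$. Poisson's formula gives
$$\int_{\mathbb R}\operatorname{Re}F=\pi\lim_{y\to\infty}y\operatorname{Re}F(iy).\tag{6}$$
Since $yz^0(\cdot,iy)\to q/2$ boundedly, $yw(iy)\to TQ^2/2$. This proves the identity.

Next, $|A|\ge1$ on $\mathbb C_+$, because $L\ge0$. So $e^{i\omega T}\overline{A(\bar\omega)}/A(\omega)$ is an inner function, analytic across $\mathbb R$. Its argument
$$\rho(\omega)=\omega T-\operatorname{Im}w(\omega)$$
is therefore nondecreasing on $\mathbb R$.

By approximation we may assume that $g$ is smooth. Let $H$ be analytic in the unit disc, with $\operatorname{Re}H(e^{i\theta})=g(Q\sin\theta)$ and $H(0)$ real. It has two properties.

* $H$ is even and has real coefficients. So it is real on the imaginary diameter, and there $H\ge g(Q)$ by the minimum principle.
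* $\operatorname{Im}H(e^{i\theta})$ is odd, and is nonnegative for $0<\theta<\pi/2$. Indeed, $g(Q\sin\theta)$ is a constant plus a positive superposition of indicators of the sets $\{|\sin\theta|<\sin a\}$, $0<a<\pi/2$. The conjugate function of such an indicator is $\frac1\pi\log\big|\frac{\sin(\theta+a)}{\sin(\theta-a)}\big|$.

Apply (6) to $F=(w-TQ\,\mathfrak z(Q))\,H(\mathfrak z(Q))$. The limit on the right is zero. For $|\omega|>Q$ we have $\operatorname{Re}F=LH\ge Lg$. For $|\omega|<Q$,
$$\operatorname{Re}F=\big(L-T\sqrt{Q^2-\omega^2}\big)g+\rho\operatorname{Im}H.$$
The last term has nonnegative integral, because $\rho(\omega)\ge\rho(-\omega)$ for $\omega>0$. Thus
$$\int Lg\le T\int_{-Q}^Q\sqrt{Q^2-\omega^2}\,g=TQ^2\Phi(Q).\qquad∎$$

Now let $q=Kr$. Take twice the logarithm of the modulus in (5), and integrate against $f(s)$. This gives
$$\frac{TQ^2}K=\int Lg+2\int\log|1+\beta e^{i\theta}|\,f(s,d\theta,d\omega)\le TQ^2\Phi(Q)+\log4.\tag{7}$$
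This proves part 1. For $K<K_c$, the function $r$ is square integrable and uniformly continuous. So $r\to0$ and the solution decays.

It remains to treat $K=K_c$ with a strict maximum. We show that **every orbit is zero**.

Formula (7) also holds for an orbit, with $e^{i\theta}$ replaced by $z_q(s,\omega)$ and $f$ by $g$. Since $\Phi(Q)<1/K_c$ for $Q>0$, the mean of $|q|^2$ over $[s,t]$ tends to zero as $s\to-\infty$. So there are $s_n\to-\infty$ with $\int_{s_n-n}^{s_n}|q|^2\to0$. Then $\zeta_n=z_q(s_n,\cdot)\to0$ on $\mathbb C_+$.

On $[s_n,t]$, the equality in (7) and the identity in Lemma 5 give
$$\int(g(0)-g)L_n=2\int\log|1+\beta_n\zeta_n|\,g\le2\int\log|1+a\beta_n\zeta_n|\,g-\log a$$
for $0<a<1$. Here we used $a|1+x|^2\le|1+ax|^2$ for $|x|\le1$.

The last integral tends to zero by (F). Letting $a\to1$, we see that $L_n\to0$ in measure. Hence $z^0_n(t,\cdot)\to0$ in measure. But $z_n^0(t,\cdot)\to z_q(t,\cdot)$ weak-$*$, so $q(t)=KZ_q(t)=0$. Lemma 1 finishes the proof. ∎

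## 4. Nearly constant orbits and Theorem B(1)

For $g\in W^{4,1}$ and bounded analytic $F$ on $\mathbb C_+$,
$$\int_{\mathbb R}Fg=\int_{\mathbb C_+}F\,d\nu,\qquad d\nu=\tfrac16y^3e^{-y}(1+i\partial_x)^4g(x)\,dx\,dy.\tag{8}$$
Indeed, both sides are weak-$*$ continuous, and they agree on the functions $e^{i\omega u}$, $u\ge0$.

We also use Poisson's formula in the following form. If $Y$ is bounded and analytic on $\mathbb C_+$, and real for real $\sigma$, then
$$\frac Y\sigma=\frac2\pi\int_0^\infty\frac{\operatorname{Re}Y|_{\omega=x}}{\sigma^2+x^2}\,dx.\tag{9}$$

In this section $g\in W^{4,1}$ is unimodal with a finite first moment, and $K>K_c$. By (2), orbits are then $C^1$ with bounded derivative. Put
$$W(Q)=\int_0^Qs\,(\Phi(s)-1/K)\,ds.$$
This function has its unique maximum at $Q_*$.

**Lemma 6.** *Fix $Q\ge0$, and define $d_q$ using $(Q,0)$. There are $\delta,c>0$, uniform for bounded $K>K_c$, with the following property. If an orbit has $d_q\le\delta$ on $(-\infty,t_1]$, then $|q(t)|\to Q_-\in\{0,Q_*\}$ as $t\to-\infty$, and*
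$$c\int_{-\infty}^{t_1}|\dot q|^2\le W(|q(t_1)|)-W(Q_-).$$

*Proof.* **Step 1: two kernels.** Write $z=z_q$ and $\mathfrak z=\mathfrak z(q(t))$. From (2),
$$\partial_t(z-\mathfrak z)=-\frac{p+\kappa}2(z-\mathfrak z)-\frac{\dot q-\mathfrak z^2\dot{\bar q}}{2\kappa},\qquad \ddot z=-p\dot z+\frac{\dot q-z^2\dot{\bar q}}2.$$
Solve these equations from $-\infty$, integrate against $\nu$, and use $q=KZ_q$. We obtain
$$q\Phi(|q|)-\frac qK=\int_{-\infty}^ta(t,s)\dot q(s)\,ds,\qquad\frac{\dot q}K=\int_{-\infty}^tb(t,s)\dot q(s)\,ds.\tag{10}$$
Here $a$ and $b$ are the real-linear maps
$$a(t,s)v=\int e^{-\frac12\int_s^t(p+\kappa)}\frac{v-\mathfrak z(s)^2\bar v}{2\kappa(s)}\,d\nu,\qquad b(t,s)v=\int e^{-\int_s^tp}\frac{v-z(s)^2\bar v}2\,d\nu.$$
By (4), their norms are at most $m(t-s)$, where
$$m(u)=C\int(1+y^{-3/2})e^{-yu}\,d|\nu|.$$
The function $m$ is bounded, and $\int_0^\infty(1+u)m(u)\,du<\infty$.

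**Step 2: positivity for a constant field.** For $q\equiv Q$, the maps are convolution kernels. Since $g$ is even, they are diagonal in the basis $(1,i)$. With $Y_\pm=(1\mp\mathfrak z(Q)^2)/2$, their entries are the real functions
$$a_\pm(u)=\int e^{-\kappa u}Y_\pm\kappa^{-1}d\nu,\qquad b_\pm(u)=\int e^{-\kappa u}Y_\pm\,d\nu.$$

For $x>0$ we have $\int\frac{\sigma}{\sigma^2+x^2}\,d\nu=\int_0^\infty\hat g(u)\cos(xu)\,du=\pi g(x)$, and the same holds at $x=0$. Put $\ell^2=Q^2+\xi^2$. Then (9) and partial fractions give
$$\int_0^\infty a_\pm(u)\cos(\xi u)\,du=\int\frac{Y_\pm\,d\nu}{\sigma^2+\ell^2}=2\int_0^\infty\operatorname{Re}Y_\pm(x)\,\frac{g(x)-g(\ell)}{\ell^2-x^2}\,dx>0.$$
Fubini's theorem applies because $\int_0^\infty\frac{|\sigma|\,dx}{|\sigma^2+x^2||\sigma^2+\ell^2|}\le\pi y^{-2}$. The sign follows from unimodality, since $\operatorname{Re}Y_\pm>0$ almost everywhere.

The Fourier transforms $\hat a_\pm,\hat b_\pm$ are continuous and vanish at infinity. So for some $\epsilon,c>0$,
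$$\operatorname{Re}\hat a_\pm(\xi)+\epsilon\big(1/K-\operatorname{Re}\hat b_\pm(\xi)\big)\ge2c\quad\text{for all }\xi\in\mathbb R.\tag{11}$$

**Step 3: perturbation.** Let $\varphi=\arg q$ if $Q>0$, and $\varphi=0$ if $Q=0$. For $t\le t_1$, the kernels $e^{-i\varphi(t)}a(t,s)e^{i\varphi(s)}$ and $e^{-i\varphi(t)}b(t,s)e^{i\varphi(s)}$ differ from those of Step 2 by at most $m_\delta(t-s)$, where
$$\|m_\delta\|_{L^1}\to0\quad\text{as }\delta\to0.\tag{12}$$
This follows from the continuity of $z_q$ in $q$ and dominated convergence.

By (10),
$$\frac d{dt}W(|q|)=\operatorname{Re}\,\dot{\bar q}\Big[\int a\dot q+\epsilon\Big(\frac{\dot q}K-\int b\dot q\Big)\Big].$$
Integrate over $[s,t_1]$. Apply Plancherel's theorem to $e^{-i\varphi}\dot q\,1_{[s,t_1]}$, and use (11) and (12). For small $\delta$ this yields
$$W(|q(t_1)|)-W(|q(s)|)\ge c\int_s^{t_1}|\dot q|^2-C\int_s^{t_1}\!\!\int_{-\infty}^sm(t-t')|\dot q(t)||\dot q(t')|\,dt'dt.$$

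The last term is bounded, because $\int um(u)\,du<\infty$. Hence $\dot q\in L^2(-\infty,t_1)$, and by Young's inequality the last term then tends to zero as $s\to-\infty$. All limits of translates of $q$ at $-\infty$ are constant orbits, so $|q|$ tends to $0$ or $Q_*$. ∎

Taking $Q=Q_*$ and $\delta<Q_*$ in Lemma 6 forces $\dot q=0$. **So (S) holds for every $K>K_c$.**

*Proof of Theorem B(1).* At $K=K_c$ the only orbit is zero, by Section 3. By compactness, all orbits are uniformly small when $K$ is close to $K_c$. So Lemma 6 applies with $Q=0$ and every $t_1$.

It gives $\dot q\in L^2(\mathbb R)$, and hence $|q|\to Q_\pm\in\{0,Q_*\}$ at $\pm\infty$. For a nonconstant orbit, $W(Q_+)>W(Q_-)$, so $Q_+=Q_*$. Apply Corollary 4. ∎

## 5. Lyapunov functionals at every coupling

### 5.1 The Gaussian

Let $g=\sqrt{\tau/\pi}\,e^{-\tau\omega^2}$, let $K>K_c$, and write $E=\sigma^2$.

Suppose $H(\sigma^2)$ is analytic for $\operatorname{Re}\sigma>0$ and polynomially bounded for $\operatorname{Re}\sigma\ge1$. Define
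$$I[H]=\int_{\operatorname{Im}\omega=1}\sigma H(\sigma^2)\,g(\omega)\,d\omega.$$
Shifting the contour gives $I[z_q/\sigma]=Z_q$.

The key point is that $I$ inverts the Laplace transform in $E$. If $H(E)=\int_0^\infty e^{-Eu}h(u)\,du$ for large real $E$, with $h$ continuous on $(0,\infty)$, then
$$I[H]=\sqrt{\pi\tau}\;h(\tau).\tag{13}$$
Indeed, the Post–Widder formula [W] and Cauchy's formula give
$$h(\tau)=\lim_{k\to\infty}\frac{(-1)^k}{k!}\Big(\frac k\tau\Big)^{k+1}H^{(k)}\Big(\frac k\tau\Big)=\lim_{k\to\infty}\frac1\pi\int_{\operatorname{Im}\omega=1}\frac{\sigma H(\sigma^2)\,d\omega}{(1+\tau\omega^2/k)^{k+1}},$$
and dominated convergence applies.

**Proposition 7.** *Every nonzero real orbit tends to $Q_*$ or $-Q_*$ as $t\to+\infty$.*

*Proof.* **Step 1: three Schrödinger operators.** For bounded real $V$ and large $E$, let $\psi$ be the solution of $4\ddot\psi=(E+V)\psi$ that decays at $-\infty$. Its Weyl function $n[V]=2\dot\psi/\psi$ solves
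$$2\dot n=E+V-n^2.\tag{14}$$

With $z=z_q$, put
$$n_\pm=\sigma\frac{1\pm z}{1\mp z}\mp q.$$
By (2), these solve (14) with $V=q^2\mp2\dot q$. They are bounded below by a positive constant for large real $\sigma$, so $n_\pm=n[q^2\mp2\dot q]$ there. Define
$$n_1=\frac{n_++n_-}2=\sigma\frac{1+z^2}{1-z^2},\qquad n_0=n[q^2],\qquad\Delta=n_0-n_1.$$

Since $q^2\ge0$, the function $n_0$ is analytic for $\operatorname{Re}\sigma>0$. Both $n_0/\sigma$ and $n_1/\sigma$ have positive real part there. For $n_0$ this follows from
$$n_0|\psi(t)|^2=\int_{-\infty}^t\Big(2|\dot\psi|^2+\tfrac12(\sigma^2+q^2)|\psi|^2\Big).$$
Their values at $\sigma=1$ are uniformly bounded. By the Schwarz–Pick lemma, $n_0$ and $n_1$ are therefore polynomially bounded for $\operatorname{Re}\sigma\ge1$, uniformly in $t$ and $q$. They depend continuously on $q$: for real $\sigma$ by contraction in the Riccati equations, and then for all $\sigma$ by Vitali's theorem.

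**Step 2: the identity.** We have $\sigma+n_1=2\sigma/(1-z^2)$. Equations (2) and (14) give, respectively,
$$\frac{q\dot z}\sigma=\sigma-n_1+\frac{q^2}{\sigma+n_1}-\partial_t\log(\sigma+n_1),$$
$$0=\sigma-n_0+\frac{q^2}{\sigma+n_0}-2\,\partial_t\log(\sigma+n_0).$$
Subtract, apply $I$, and use $q=KZ_q$. The functional
$$\mathcal L=\frac{q^2}{2K}-I\Big[2\log\Big(1+\frac{n_0}\sigma\Big)-\log\Big(1+\frac{n_1}\sigma\Big)\Big]$$
is real and continuous on the compact set of real orbits, and it satisfies
$$\dot{\mathcal L}=I\Big[\Delta+\frac{q^2\Delta}{(\sigma+n_0)(\sigma+n_1)}\Big].\tag{15}$$

**Step 3: the sign.** Let $B$ be Brownian motion with generator $4\partial^2$, started at $t-x$. Let $S$ be its hitting time of $t$. The Feynman–Kac formula reads
$$\frac{\psi(t-x)}{\psi(t)}=\mathbb E\exp\Big(-\int_0^S\big(E+V(B)\big)\Big).$$

The density of $S$ is $\frac{x}{4\sqrt\pi}u^{-3/2}e^{-x^2/16u}$. Given $S=u$, the path $t-B$ is a scaled three-dimensional Bessel bridge from $x$ to $0$. As $x\downarrow0$ it converges in law to the excursion $\mathbf e$ of length $u$ [RY].

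Now $n=\lim_{x\downarrow0}\frac2x\big(1-\psi(t-x)/\psi(t)\big)$. Applying this to the three potentials gives, for large $E$,
$$\Delta=\frac1{2\sqrt\pi}\int_0^\infty\frac{e^{-Eu}}{u^{3/2}}\;\mathbb E\Big[e^{-\int_0^uq^2(t-\mathbf e)}\Big(\cosh\Big(2\int_0^u\dot q(t-\mathbf e)\Big)-1\Big)\Big]du.$$
The passage to the limit is dominated, because the bracket is at most $\cosh(2u\|\dot q\|_\infty)-1$.

Thus $\Delta$ is the Laplace transform of a continuous nonnegative function. That function is positive at $u=\tau$ unless $\dot q\equiv0$ on $(-\infty,t]$. To see this, note that the support of the excursion contains paths that stay near any given positive level for almost the whole time.

By (9), each $1/(\sigma+n_j)$ is the Laplace transform of a nonnegative function bounded by $Cu^{-1/2}$. Products of transforms correspond to convolutions. Hence (13) and (15) give $\dot{\mathcal L}(t)\ge0$, with equality only if $q$ is constant on $(-\infty,t]$.

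**Step 4: conclusion.** On any limit of translates of $q$ at $\pm\infty$, the functional $\mathcal L$ is constant. Such limits are therefore constant orbits, and $q(t)\to q_\pm\in\{0,Q_*,-Q_*\}$.

If $q_-\neq0$, then $q$ is constant by (S). If $q_-=0$ and $q\not\equiv0$, then $\mathcal L$ is not constant, so $q_+\ne0$. ∎

By Corollary 4, Kuramoto's scenario holds on $X_{\rm sym}$. To go beyond symmetric data, we show that orbits leaving incoherence are automatically real.

**Lemma 8.** *There is $\delta\in(0,Q_*)$ such that every orbit with $|q|\le\delta$ on $(-\infty,0]$ is a constant rotation of a real orbit.*

*Proof.* Rotate so that $q(0)$ is real. Since $g$ is even, $\bar q$ is also an orbit. Put $u=q-\bar q$.

The derivative of the map $q\mapsto Z_q$ has the kernel $b$ of Section 4. The bounds on $b$ given there did not use the orbit equation. For the zero field, $b=\hat g/2$. Integrating along the segment from $\bar q$ to $q$ and using (12), we get
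$$u-\tfrac K2\int_{-\infty}^t\hat g(t-s)u(s)\,ds=F,\qquad\|F\|\le o(1)\|u\|\quad(\delta\to0).$$
Here the norms are supremum norms on $(-\infty,0]$.

Since $\hat g$ is positive and strictly decreasing on $[0,\infty)$, we have $\operatorname{Im}\chi(\mu)\neq0$ for nonreal $\mu$ with $\operatorname{Re}\mu\ge0$. Also $\chi'<0$ on $[0,\infty)$. So $\lambda$ is the only zero of $1-K\chi$ in the closed right half-plane, and it is simple.

The function $(1-K\chi(\mu))/(\mu-\lambda)$ is the Laplace transform of the integrable function $\frac K2\int_t^\infty e^{-\lambda(s-t)}\hat g(s)\,ds$. Hence $(1-K\chi)\frac{\mu+\lambda}{\mu-\lambda}$ equals $1$ plus the transform of an $L^1$ function, and it has no zeros for $\operatorname{Re}\mu\ge0$. By the Paley–Wiener theorem [GLS, Ch. 2, Thm 4.1], its reciprocal has the same form. Therefore
$$u-2\lambda v=\tilde F,\qquad v(t)=\int_{-\infty}^te^{-\lambda(t-s)}u(s)\,ds,\qquad\|\tilde F\|\le C\|F\|.$$

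Now $\dot v=\lambda v+\tilde F$, and $u(0)=0$ gives $v(0)=-\tilde F(0)/2\lambda$. Solving backwards yields $\|u\|\le C\|F\|$. For small $\delta$ this forces $u=0$ on $(-\infty,0]$.

For $t>0$ we then have $|u(t)|\le K\int_0^tm(t-s)|u(s)|\,ds$, so $u\equiv0$. ∎

*End of the proof of Theorem B(2).* Let $\mathcal G$ be the union of $\mathcal B$ and the set of data whose solutions decay. By Lemmas 2 and 3, it suffices to show that every $f_0\in X_{\rm sym}$ is interior to $\mathcal G$. This is clear if $f_0\in\mathcal B$.

Otherwise the solution decays, so $|q|\le\delta/2$ after some time $T$. Suppose $f_0^n\to f_0$ with $f_0^n\notin\mathcal G$. By Lemma 8 and Proposition 7, the only orbit bounded by $\delta$ is zero. So for large $n$ there is a first time $t_n>T$ with $|q^n(t_n)|=\delta$, and $t_n\to\infty$.

A limit orbit along $t_n$ is nonzero and bounded by $\delta$ on $(-\infty,0]$. By Lemma 8 and Proposition 7 it has $d\to0$. Lemma 2 then gives $f_0^n\in\mathcal B$ for infinitely many $n$, a contradiction. ∎

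### 5.2 Cauchy mixtures: Theorem B(3)

Here $Z_q(t)=\int z_q(t,iy)\,\Pi(dy)$. For $\sigma=y$, solve (2) for $q$:
$$q=\frac{v+\bar vz^2}{1-|z|^4},\qquad v=2(\dot z+yz).$$
It follows that
$$\operatorname{Re}(\bar q\dot z)+y\,\partial_t\log(1-|z|^2)=2\,\frac{|\dot z|^2+\operatorname{Re}\big((\bar z\dot z)^2\big)}{1-|z|^4}\ge|\dot z|^2.$$

By (2) and (4), both $\dot z$ and $y\log(1-|z|^2)$ are bounded uniformly in $y$. So on every orbit the bounded functional
$$\mathcal L=\frac{|q|^2}{2K}+\int y\log\big(1-|z_q(t,iy)|^2\big)\,\Pi(dy)$$
satisfies $\dot{\mathcal L}\ge\int|\dot z|^2\,d\Pi\ge|\dot q|^2/K^2$.

Along constant fields $Q$ we have $-y\,d\log(1-\mathfrak z^2)=Q\,d\mathfrak z$. An integration by parts then shows that $\mathcal L=W(|q|)$ on constant orbits.

Since $W(Q_*)>W(0)$, every nonconstant orbit tends to $0$ at $-\infty$ and has $d_q\to0$ at $+\infty$. In particular (S) holds, and Corollary 4 applies. ∎

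## 6. Proof of Theorem C

Put $M=\int|\omega|g$ and $r_2=\int e^{2i\theta}f$. We first fix a small $\eta>0$, and then take $K$ large.

**Step 1: a dichotomy.** There is $c=c(\eta,g)>0$ such that every analytic $z$ on $\mathbb C_+$ with $|z|\le1$ satisfies
$$\Big|\int zg\Big|\le1-\eta\quad\Longrightarrow\quad\Big|\int z^2g\Big|\le1-2c.$$
Otherwise, normal families and (F) produce a $z$ with $|\int zg|\le1-\eta$ and $|\int z^2g|=1$. Then $z^2$ equals a unimodular constant on a set of positive measure. By boundary uniqueness, $z$ is a unimodular constant, which is a contradiction.

By Lemma 1, along any solution and at all late times, $|r|\le1-\eta$ implies $|r_2|\le1-c$. We also have
$$\dot r=i\int\omega e^{i\theta}f+\frac K2(r-\bar rr_2).\tag{16}$$
So at late times, and at all times on orbits,
$$\partial_t|r|\ge\tfrac12Kc|r|-M\quad\text{whenever }0<|r|\le1-\eta.\tag{17}$$

Put $\delta=4M/(Kc)$, and take $K$ so large that $\delta<1-\eta$. Then either $|r|\ge1-\eta$ eventually, or $|r|\le\delta$ eventually.

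**Step 2: the second alternative is meagre.** Suppose $f_0$ is interior to the closed set $\{|r|\le\delta\text{ on }[T,\infty)\}$. At a late time, taken as the origin, push $f$ forward by $\theta\mapsto\theta-\epsilon\sin\theta$. For small $\epsilon>0$, the new solution still has $|\tilde r|\le\delta$ for all $t\ge0$.

Put $v=\tilde r-r$. Then $v(0)=\frac\epsilon2(1-r_2)+O(\epsilon^2)$, so $|v(0)|>c\epsilon/4$. Corresponding characteristics differ by at most $N(t)$, where
$$\dot N=K|v|+K\delta N,\qquad N(0)=\epsilon.$$
By (16),
$$\partial_t|v|\ge\tfrac12Kc|v|-(M+K\delta)N.$$
Whenever $|v|/N=c/4$, it follows that
$$\partial_t(|v|/N)\ge Kc^2/16-M-K\delta(1+c/4).$$

This is positive for large $K$, because $K\delta=4M/c$ is fixed. Hence $|v|\ge cN/4$ for all time. Then $N$, and with it $|v|$, grows exponentially. This contradicts $|v|\le2$.

**Step 3: uniqueness of coherent orbits.** Rescale time so that the coupling is $1$ and the density is $g_K(\omega)=Kg(K\omega)$. Below, $o(1)$ refers to $\eta\to0$ and $K\to\infty$, and norms are supremum norms on $(-\infty,0]$.

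Let $q=Re^{i\varphi}$ be an orbit with $R\ge1-\eta$ on $(-\infty,0]$. Put $\varpi=\dot\varphi$ and $\zeta=e^{-i\varphi}z_q$. Then
$$\dot\zeta=i(\omega-\varpi)\zeta+\tfrac R2(1-\zeta^2).\tag{18}$$
Differentiating $\operatorname{Im}\int\zeta g_K=0$ gives the second of the equations
$$R=\int\zeta g_K,\qquad\varpi=\frac1R\operatorname{Re}\int\omega\zeta g_K-\frac12\operatorname{Im}\int(\zeta-1)^2g_K.\tag{19}$$
Since $|\zeta-1|^2\le2(1-\operatorname{Re}\zeta)$, we get $|\varpi|\le2M/K+\eta=o(1)$.

Take two such orbits. Write $[\,\cdot\,]$ for the difference of corresponding quantities, and put $D=\|[R]\|+\|[\varpi]\|$. With a fixed smooth cutoff, split $g_K=g_c+g_t$, where $g_c$ is supported in $|\omega|\le\frac1{10}$ and $g_t$ in $|\omega|\ge\frac1{20}$.

*The core.* While $|\zeta-1|\le\frac12$, equation (18) gives
$$\partial_t|\zeta-1|\le\tfrac32|\omega-\varpi|-\tfrac34R\,|\zeta-1|.$$
So this disc is invariant when $|\omega|,|\varpi|\le\frac1{10}$ and $R\ge\frac9{10}$. On it, (18) contracts at rate at least $R/2$ for $\operatorname{Im}\omega\ge0$. Starting from $\zeta=1$ in the remote past, we obtain
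$$|\zeta-1|\le C|\omega|+o(1),\qquad|[\zeta]|\le C\|[\varpi]\|+\big(C|\omega|+o(1)\big)\|[R]\|.$$
These bounds hold for $\omega\in\mathbb C_+$ with $|\omega|\le\frac1{10}$, and hence for the boundary values.

*The tail.* Interpolate linearly between the two pairs $(R,\varpi)$ and use (4). This gives $|[\zeta]|\le y^{-1}(1+y^{-1})D$ on $\mathbb C_+$. The hypothesis on $g$ implies
$$\|g_t\|_{W^{4,1}}+\|\omega g_t\|_{W^{4,1}}\to0\quad(K\to\infty).$$
Apply (8) to $g_t$ and to $\omega g_t$. The tail then contributes $o(1)D$ to the differences in (19).

Combining the two parts in (19),
$$\|[\varpi]\|\le o(1)D,\qquad\|[R]\|\le C\|[\varpi]\|+o(1)D.$$
Thus $D=0$ for small $\eta$ and large $K$. Comparing an orbit with its own backward translates shows that $(R,\varpi)$ is constant on $(-\infty,0]$. The constant is the same for all such orbits.

**Step 4: conclusion.** Such orbits exist, by Steps 1 and 2, Baire's theorem and Lemma 1. Let $(Q,\Omega)$ be their parameters in the original units.

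If a solution has $|r|\ge1-\eta$ eventually, all its limit orbits have $d\equiv0$, so it synchronizes to $(Q,\Omega)$. By (17), $Q/K>1-\eta$, so Step 3 also proves (S). The synchronizing set is open by Lemma 2 and dense by Step 2. Every other solution has $\limsup|r|\le4M/(Kc)$. ∎
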